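\documentclass[10pt]{iopart}
\usepackage{iopams}
\usepackage{cite}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\pa}{\partial}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\dv}{\mathop{\mathrm{div}}\nolimits}
\newcommand{\sech}{\mathop{\mathrm{sech}}\nolimits}
\newcommand{\eop}{\hfill$\blacksquare$\par\medskip}

\begin{document}

\title[A polarized kinetic equation for the Efroimsky--Isaacson formalism]
{The Efroimsky--Isaacson formalism closed by a kinetic equation for
polarized gravitational and electromagnetic waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Efroimsky--Isaacson system is reduced rigorously to closed equations
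for the average fields and a gauge-invariant coherency matrix of the waves.
For the nonlinear Einstein--Maxwell equations we prove that this matrix obeys
a Vlasov--von Neumann equation, which contains the parallel transport of
polarization and the conversion between gravitons and photons. The equation
holds for the whole wave field and separately at each scale of wavelength.
No symmetry, gauge condition, WKB form or bound on second derivatives is
assumed. Exact solutions with complete conversion illustrate the result.
\end{abstract}

\section{Introduction}

Gravitational waves curve the spacetime through which they travel. Isaacson
\cite{isaac}, using the averaging of Brill and Hartle \cite{bh}, described this
effect for short waves, and Efroimsky \cite{efr} developed a scheme suited to
long ones. Sv\'\i tek and Podolsk\'y \cite{sp} showed that the two schemes conflict
at high frequencies and merged them into a single formal system. It consists of
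an Einstein equation for the average metric and a nonlinear equation for the
waves. They left open how the nonlinear terms affect the propagation.

A rigorous approach goes back to Burnett \cite{burnett}, who replaced averages
by weak limits and conjectured that the waves act as massless Vlasov matter.
Green and Wald \cite{gw} proved that the effective stress-energy tensor is
traceless and satisfies the weak energy condition. The Vlasov equation was
derived under $U(1)$ symmetry \cite{hl1,gt} and under angular regularity
\cite{lr}; see the review \cite{survey}. The strongest published result known to us
is that of Huneau and Luk \cite{hl2}. It treats vacuum metrics in generalized
wave coordinates, with a perturbation of size $\lambda$ whose first and second
derivatives are $O(1)$ and $O(\lambda^{-1})$.

The Vlasov equation governs only the {\it intensity}. Indeed, it is pointed out in
\cite{hl2} that the cancellation used there applies to one scalar combination of
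the wave correlations and not to their individual components. The parallel
transport of {\it polarization} is known for linear waves and within WKB
expansions \cite{isaac,cb,touati}. The same is true of the conversion between
gravitational and electromagnetic waves in a background field
\cite{gerts,gerlach}; see \cite{cf} for a recent treatment by density matrices.
These arguments do not show whether a general self-gravitating wave field, with
all directions and many scales present, depolarizes or converts itself.

Here we answer this question. In section~2 we recall the formalism and introduce
the coherency matrix of the waves. In section~3 we prove that, in the limit, this
matrix evolves unitarily along the null geodesics of the average metric.

\section{The formalism}

We work in dimension $d\geq4$, with $G=c=1$, and distinguish three sets of fields:
\begin{enumerate}
\item the {\it physical fields} $g=g_n$, $F=F_n$, a sequence of smooth solutions of
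the source-free Einstein--Maxwell equations, so that
\begin{equation}\label{em}
\fl R_{\mu\nu}(g)=\mathcal{R}_{\mu\nu}(g,F)\equiv
2g^{\rho\sigma}F_{\mu\rho}F_{\nu\sigma}
+\frac{2\Lambda-g^{\alpha\rho}g^{\beta\sigma}F_{\alpha\beta}F_{\rho\sigma}}{d-2}\,
g_{\mu\nu}\ ;
\end{equation}
\item the {\it average fields} $q$, $\cF$, a smooth Lorentzian metric and a smooth
two-form;
\item the {\it waves} $h=g-q$ and $f=F-\cF$.
\end{enumerate}
The index $n$ is usually suppressed. The derivative $\nabla$ and the raising of
indices refer to $q$, except that $g^{\mu\nu}$ is the inverse of $g$. Efroimsky's
vacuum premetric drops out of the final equations of \cite{sp} and will not be
needed. For $F=0$ and $\Lambda=0$ those equations are
\begin{equation}\label{spsys}
\fl R^{(1)}_{\mu\nu}+R^{(2)}_{\mu\nu}-\langle R^{(2)}_{\mu\nu}\rangle_L
+R^{(3)}_{\mu\nu}+\ldots=0\ ,\qquad
R_{\mu\nu}(q)=-\langle R^{(2)}_{\mu\nu}\rangle_L\ ,
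\end{equation}
where $R^{(j)}$ has degree $j$ in $h$ and $L$ is the averaging length. In place of
the series we use the exact identity
\begin{equation}\label{ricci}
\fl R_{\mu\nu}(g)=R_{\mu\nu}(q)+\nabla_\rho C^\rho_{\mu\nu}-\nabla_\mu C^\rho_{\rho\nu}
+C^\rho_{\rho\sigma}C^\sigma_{\mu\nu}-C^\rho_{\mu\sigma}C^\sigma_{\rho\nu}\ ,
\end{equation}
with $C^\rho_{\mu\nu}=\frac12g^{\rho\sigma}(\nabla_\mu h_{\sigma\nu}
+\nabla_\nu h_{\sigma\mu}-\nabla_\sigma h_{\mu\nu})$. Our hypotheses are as follows.
\begin{enumerate}
\item[] {\bf Assumption 1.} $h\to0$ locally uniformly.
\item[] {\bf Assumption 2.} $\pa h$ and $f$ are locally bounded in $L^p$, uniformly
in $n$, for every $p<\infty$.
\item[] {\bf Assumption 3.} $f\to0$ weakly.
\end{enumerate}
They include Isaacson's regime and Burnett's Lipschitz bound, and they allow
arbitrarily many scales of wavelength at once. The weak limit is the
Brill--Hartle average, with $n\to\infty$ taken before $L\to0$.

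On a coordinate ball we can write $f=\rmd a$, with $a$ smooth, bounded in $W^{1,p}$
and tending to zero in $L^p$. This follows from the regularized Poincar\'e operator
\cite{cmc}, which inverts $\rmd$ on closed forms and gains one derivative in $L^p$.
The pair $u=(h,a)$ takes values in the space $\cV$ of (complex) pairs
$(e_{\mu\nu},b_\mu)$ with $e$ symmetric. For a covector $\xi\neq0$ the {\it gauge}
amplitudes are
\[
\cG_\xi=\{(\xi_\mu Y_\nu+\xi_\nu Y_\mu,\ c\,\xi_\mu)\}\ ,
\]
and for null $\xi$ the {\it transverse traceless} amplitudes are
\[
\cT_\xi=\{(e,b):\ \xi^\mu e_{\mu\nu}=0,\ e^\mu{}_\mu=0,\ \xi^\mu b_\mu=0\}\ .
\]
The {\it polarization space} is
$\cP_\xi=\cT_\xi/(\cT_\xi\cap\cG_\xi)\subset\cV/\cG_\xi$. Its elements consist of a
trace-free symmetric tensor and a vector on the Euclidean screen $\xi^\perp/\xi$.
We give it the norm
\begin{equation}\label{norm}
\|(e,b)\|^2={\textstyle\frac14}e_{\mu\nu}\bar e^{\mu\nu}+2b_\mu\bar b^\mu\ .
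\end{equation}
Parallel transport along null geodesics acts unitarily on these spaces. A dot
will denote the corresponding covariant derivative, with $\dot x^\mu=\xi^\mu$.
The screen vector $E_\mu=\cF_{\mu\nu}\xi^\nu$ defines the {\it mixing operator}
\begin{equation}\label{mix}
K(e,b)=\left(2(E_\mu b_\nu+E_\nu b_\mu)^{\rm TF},\
-{\textstyle\frac12}e_{\mu\nu}E^\nu\right)\ ,
\end{equation}
where TF is the trace-free part on the screen. It is skew-adjoint for (\ref{norm}).

It remains to describe the wave content. Fix any sequence of wavelengths
$\varepsilon=\varepsilon_n\to0$. A {\it test symbol} of order $m$ is a smooth
function $A(x,\xi)$, $\xi\neq0$, compactly supported in $x$, which is either
(H) positively homogeneous of degree $m$ in $\xi$, or (S) compactly supported in
$\xi\neq0$. Let $A_n$ be the pseudodifferential operator with symbol
$\varepsilon^{-m}A(x,\varepsilon\xi)$, cut off near $\xi=0$. In both cases these
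symbols are bounded in the standard class $S^m$.

By \cite{tartar,gerard,gmmp}, along a subsequence there is a non-negative
matrix-valued measure $N$ such that
\begin{equation}\label{defN}
\lim_{n\to\infty}\int u^\dagger A_nu\,\rmd{\rm vol}_q=\int\tr(A\,\rmd N)
\end{equation}
for test symbols of order two. We admit in (\ref{defN}) only those sesquilinear
forms $A$ on $\cV$ which vanish when either argument lies in $\cG_\xi$. Thus $N$ is
a matrix on $\cV/\cG_\xi$, and it does not depend on the potential $a$.
Symbols (H) define the {\it total} coherency matrix, a measure on positions and
directions which is integrated against functions of degree two. Symbols (S)
define the {\it spectral} coherency matrix at the scale $\varepsilon$, a measure on
positions and momenta.

\section{Extension to include polarization and conversion}

\subsection{The closed system}

\begin{theorem}\label{main}
Under Assumptions 1--3, the total coherency matrix and each spectral coherency
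matrix have the following properties.
\begin{enumerate}
\item[(a)] $N$ is unchanged if $(g_n,F_n)$ is transformed by diffeomorphisms which
tend to the identity locally in $C^1$ and are locally bounded in every $W^{2,p}$.
\item[(b)] $N$ is concentrated on the null cone of $q$, and its values are
non-negative Hermitian operators on $\cP_\xi$.
\item[(c)] $N$ satisfies $\dot N=[K,N]$ in the weak sense. That is, for every test
symbol $B$ of order one on the null cone, with values in the operators on $\cP_\xi$,
\begin{equation}\label{kin}
\int\tr\left((\dot B+[B,K])\,\rmd N\right)=0\ .
\end{equation}
\end{enumerate}
Moreover, $\rmd\cF=0$, $\nabla^\mu\cF_{\mu\nu}=0$, and the total matrix satisfies
\begin{equation}\label{back}
R_{\mu\nu}(q)=\mathcal{R}_{\mu\nu}(q,\cF)+\int\xi_\mu\xi_\nu\,\tr\rmd N\ ,
\end{equation}
where the integral is over the directions at a given point.
\end{theorem}

Equations (\ref{kin}), (\ref{back}) and the Maxwell equations form a closed system
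for $(q,\cF,N)$, which replaces (\ref{spsys}). Scalar symbols $B$ in (\ref{kin}) give
the Vlasov equation for $\tr N$. The remaining components, fifteen of sixteen when
$d=4$, are the main content of the theorem. They have three consequences.

First, {\it there is no depolarization}. Choose locally an orthonormal frame of $\cP$
whose members solve $\dot\psi=K\psi$. In this frame (\ref{kin}) says that every
entry of $N$ solves the scalar Vlasov equation. Hence the density matrix
$\varrho=\rmd N/\rmd\tr N$ obeys $\dot\varrho=[K,\varrho]$ along almost every ray,
and its eigenvalues are constants of motion. If $\cF=0$, and in particular in
vacuum, it is parallel transported.

Second, for $d=4$ {\it each sign of helicity is conserved}. Let $m,\bar m$ be a complex
null basis of the screen. The span of $(m\otimes m,0)$ and $(0,m)$ is parallel and
invariant under $K$, and so is its conjugate. Taking for $B$ a multiple of either
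projector gives two separate Vlasov equations.

Third, since (\ref{kin}) holds for every spectral matrix, these statements are true
{\it at each scale}. Frequencies change only by the redshift of the metric $q$.

The obstacle to a proof is that the nonlinear terms in the wave equation are of
the same size as the terms which produce (\ref{kin}). We first show that cubic
correlations of waves behave as if all three waves were collinear. We then
remove the gauge components, after which no collinear coupling survives.

\subsection{Interaction of three waves}\label{three}

We work on $\mathbb{R}^d$. A sequence is called {\it bounded} or {\it small} if it is
bounded, or tends to zero, in $L^p$ for every $1<p<\infty$. By interpolation, a
bounded sequence which tends to zero in $L^2$ is small. For each $n$, the functions
considered have derivatives of all orders in all these spaces.

Let $\cM^s$ be the class of Fourier multipliers with
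$|\pa^\alpha P(\xi)|\leq C_\alpha|\xi|^{s-|\alpha|}$ for $\xi\neq0$. Multipliers may
depend on $n$, provided that the constants do not. Those in $\cM^0$ are bounded on
every $L^p$ by Mikhlin's theorem. The first lemma is a form of the Coifman--Meyer
decomposition \cite{cm} of Calder\'on's commutator \cite{cal}.

\begin{lemma}\label{comm}
For $P\in\cM^1$ there is a representation
\begin{equation}\label{rep}
\int([P,\phi]v)\,w=\sum_j\mathbb{E}\int(A_j\pa_{\alpha_j}\phi)(A_j'v)(A_j''w)\ .
\end{equation}
Here $\mathbb{E}$ averages over a random parameter, and the multipliers do not
depend on $\phi,v,w$. For fixed $j$ they stay in a bounded subset of $\cM^0$. The
product of their norms on any three $L^p$ spaces is at most a summable sequence.
These bounds depend on $P$ only through its constants $C_\alpha$.
\end{lemma}

\noindent{\it Proof.} The left side has the symbol $P(-\xi_3)-P(\xi_2)$ on
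$\xi_1+\xi_2+\xi_3=0$, where $\xi_1,\xi_2,\xi_3$ are the frequencies of $\phi,v,w$.
Insert a dyadic partition $\beta_l(\xi_2)\beta_{l'}(\xi_3)$, with $\beta_l$ supported
in $2^{l-1}\leq|\xi|\leq2^{l+1}$.

If $|l-l'|\leq3$, replace $P$ by a smooth truncation $P_l$ to a larger annulus. The
symbol becomes $\xi_1\cdot\int_0^1\nabla P_l((1-t)\xi_2-t\xi_3)\,\rmd t$. The
integral is smooth in $(2^{-l}\xi_2,2^{-l}\xi_3)$, uniformly in $l$. Its Fourier
series separates the variables, with rapidly decreasing coefficients.

If $l<l'-3$, then $|\xi_1|\sim2^{l'}$. Insert an annular cut-off in $\xi_1$ and the
factor $\xi_1\cdot\xi_1/|\xi_1|^2$. The term $P(\xi_2)$ then gives a product of three
annular multipliers with the summable weight $2^{l-l'}$. In the term $P(-\xi_3)$
write $\sum_{l<l'-3}\beta_l=1-\sum_{l\geq l'-3}\beta_l$. Only boundedly many
values of $l-l'$ contribute to the last sum. The case $l'<l-3$ is symmetric.

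We obtain a series, with summable bounds, of expressions of the two forms
\[
\sum_l\int(\Delta_lv_1)(\Delta_l'v_2)\,v_3\ ,\qquad
\sum_l\int(\Delta_lv_1)(\Delta'_{l+j}v_2)(\Delta''_{l+j'}v_3)\ .
\]
Here $(v_1,v_2,v_3)$ is a permutation of $(\pa_\alpha\phi,v,w)$, and each $\Delta_l$ is
a smooth annular multiplier at scale $2^l$. A sum $\sum_l\zeta_l\Delta_l$ with
$|\zeta_l|=1$ is bounded in $\cM^0$. Independent random signs $\zeta_l$ put the first
expression in the form (\ref{rep}). Independent random cube roots of unity do the
same for the second, since $\mathbb{E}\,\zeta_l\zeta_{l'}\zeta_{l''}$ is $1$ if
$l=l'=l''$ and $0$ otherwise. \eop

In particular, for exponents in $(1,\infty)$ with $1/r=1/p+1/s$,
\begin{equation}\label{cald}
\|[P,\phi]v\|_r\leq C\|\pa\phi\|_p\|v\|_s\ .
\end{equation}

Suppose now that $g^{\alpha\beta}$ has bounded gradient, equals a fixed constant matrix
outside a fixed ball, and converges uniformly to a smooth Lorentzian
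$q^{\alpha\beta}$. Put $\Box=\pa_\alpha g^{\alpha\beta}\pa_\beta$ and
$\Box_q=\pa_\alpha q^{\alpha\beta}\pa_\beta$. We call a sequence $\phi$ a {\it ripple} if
\begin{itemize}
\item $\phi$ is small, while $\pa\phi$ and $\Box\phi$ are bounded;
\item $\pa\phi$ is small outside some fixed ball.
\end{itemize}
Ripples are preserved by conjugation and by multiplication by $\chi\in C_c^\infty$.
They are also preserved by $A\in\cM^0$. Indeed,
\[
\Box A\phi=A\Box\phi-[\pa_\alpha A,g^{\alpha\beta}]\pa_\beta\phi
+(\pa_\alpha g^{\alpha\beta})A\pa_\beta\phi
\]
is bounded by (\ref{cald}). The same estimate shows that $[A,\chi]\pa\phi$ is small,
so $A\pa\phi$ is small away from any compact set outside which $\pa\phi$ is small.

A symbol in $S^m$ with compact support in $x$ is a rapidly convergent sum of
products $c(x)P(\xi)$, by Fourier expansion in $x$. For $m=0$ the corresponding
operators therefore preserve ripples too. Finally, $\Box_q(\chi\phi)\to0$ in
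$H^{-1}$, by Rellich's theorem and the uniform convergence of $g$. By ellipticity,
the part of $\pa(\chi\phi)$ microlocalized away from the null cone is small.

\begin{lemma}\label{cubic}
For any three ripples,
\begin{eqnarray}
\int q^{\alpha\beta}\pa_\alpha\phi_1\,\pa_\beta\phi_2\,\pa_\gamma\phi_3\to0\ ,
\label{null0}\\
\int(\pa_\alpha\phi_1\,\pa_\beta\phi_2-\pa_\beta\phi_1\,\pa_\alpha\phi_2)\,
\pa_\gamma\phi_3\to0\ .\label{null1}
\end{eqnarray}
\end{lemma}

Statements of this kind at a single scale appear in \cite{hl1,gt,hl2}. The argument
for (\ref{null0}) is theirs, and the gain from a small angle in (\ref{null1}) is
the idea of \cite{ip} used in \cite{hl2}. To allow widely different wavelengths we
supplement it by a conservation law.

\medskip\noindent{\it Proof.} In (\ref{null0}) we may replace $q$ by $g$. Up to small
terms, $2g^{\alpha\beta}\pa_\alpha\phi_1\pa_\beta\phi_2$ equals $\Box(\phi_1\phi_2)$.
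Move $\Box$ to the third factor. The sequence
$\Box\pa_\gamma\phi_3=\pa_\gamma\Box\phi_3
-\pa_\alpha(\pa_\gamma g^{\alpha\beta}\pa_\beta\phi_3)$ is bounded in $H^{-1}$, whereas
$\phi_1\phi_2\to0$ in $H^1$. This proves (\ref{null0}).

For (\ref{null1}), all angles are Euclidean angles between lines, and the spectrum
of a function is the support of its Fourier transform. Let $\Pi_\omega(\xi)$ be a
smooth, even, homogeneous partition of unity into sectors of width $\delta$ around
a $\delta$-net of lines $\omega$. Stretching the directions orthogonal to $\omega$ by
$1/\delta$ makes $\Pi_\omega$ bounded in $\cM^0$ and does not change multiplier norms.
So the $\Pi_\omega$ are bounded on $L^p$ uniformly in $\delta$. For the same reason, if
the spectrum of $v$ is within an angle $O(\delta)$ of a unit covector $k$, then
\begin{equation}\label{narrow}
\|\pa_\alpha v-k_\alpha v'\|_p\leq C\delta\|v'\|_p\ ,\qquad
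v'\equiv\delta^{\mu\nu}k_\mu\pa_\nu v\ .
\end{equation}
The map $v\mapsto(\Pi_\omega v)$ has norm $O(1)$ from $L^2$ to $\ell^2(L^2)$, and
$O(\delta^{-(d-1)/2})$ from $L^4$ to $\ell^2(L^4)$. By interpolation we can fix
$s>2$, close to $2$, such that
\begin{equation}\label{orth}
\sum_\omega\|\Pi_\omega v\|_s^2\leq C\delta^{-1/2}\|v\|_s^2\ .
\end{equation}
For the rest of the proof $p$ is defined by $1/p+2/s=1$.

\medskip\noindent{\it Step 1: one direction is separated.} Suppose that the spectrum
of $\phi_1$ makes an angle at least $\theta>0$, independent of $n$, with those of
$\phi_2$ and $\phi_3$. We claim that
\begin{equation}\label{sep}
\int\pa_\alpha\phi_1\,\pa_\beta\phi_2\,\pa_\gamma\phi_3\to0\ .
\end{equation}
Constants in this step may depend on $\theta$, and $\delta$ is small compared with them.

Let $\chi\geq0$ be supported in a ball where $q^{\alpha\beta}$ is within $\delta$ of its
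central value $q_0^{\alpha\beta}$. By the remarks above, we can apply multipliers to
$\chi\phi_i$ to get ripples $\psi_i$ for which $\pa\psi_i-\chi\pa\phi_i$ is small,
the spectra remain separated by $\theta/2$, and
$|q_0(\xi,\xi)|\leq3\delta|\xi|^2$ on each spectrum.

Non-parallel null covectors are never orthogonal. Hence
$|q_0(\xi_1,\xi_2)|\geq c|\xi_1||\xi_2|$ for $\xi_i$ in the spectrum of $\psi_i$.
If $\xi_1+\xi_2+\xi_3=0$, expanding $q_0(\xi_3,\xi_3)$ gives
\[
|\xi_1||\xi_2|\leq C\delta\,(|\xi_1|^2+|\xi_2|^2)\ .
\]
So $|\xi_1|\leq C\delta|\xi_2|$ or $|\xi_2|\leq C\delta|\xi_1|$. The second possibility
would make $\xi_3$ almost parallel to $\xi_1$ and is excluded. Consequently $\xi_2$ and
$\xi_3$ make an angle $O(\delta)$.

We therefore only need pairs $v=\Pi_\omega\psi_2$, $w=\Pi_{\omega'}\psi_3$ whose spectra
are within $O(\delta)$ of one unit $q_0$-null covector $k$. Write
$k^\mu=q_0^{\mu\nu}k_\nu$ and consider the energy current
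\[
J^\mu=g^{\mu\nu}(w'\pa_\nu v+v'\pa_\nu w)
-\delta^{\mu\sigma}k_\sigma\,g^{\rho\nu}\pa_\rho v\,\pa_\nu w\ .
\]
Its divergence
$\pa_\mu J^\mu=w'\Box v+v'\Box w-(g^{\rho\nu})'\pa_\rho v\,\pa_\nu w$ is bounded. By
(\ref{narrow}),
\[
\|J^\mu-2k^\mu v'w'\|_{s/2}\leq C\delta\|\pa v\|_s\|\pa w\|_s+o(1)\ .
\]
On the spectrum of $\psi_1$ we have $|k^\mu\xi_\mu|\geq c|\xi|$. Thus
$\pa_\alpha\psi_1=k^\mu\pa_\mu Z\psi_1$, where $Z$ is a truncation of
$\xi_\alpha/(k^\mu\xi_\mu)$, bounded in $\cM^0$ uniformly in $\delta$ and $k$. Since
$Z\psi_1$ is small, $\int J^\mu\pa_\mu Z\psi_1\to0$. Using (\ref{narrow}) once more,
\[
\left|\int\pa_\alpha\psi_1\,\pa_\beta v\,\pa_\gamma w\right|
\leq C\delta\|\pa\psi_1\|_p\|\pa v\|_s\|\pa w\|_s+o(1)\ .
\]
Each $\omega$ has boundedly many partners $\omega'$, so (\ref{orth}) gives
\[
\fl\left|\int\chi^3\pa_\alpha\phi_1\,\pa_\beta\phi_2\,\pa_\gamma\phi_3\right|
\leq C\delta^{1/2}\|\chi\pa\phi_1\|_p\|\chi\pa\phi_2\|_s\|\chi\pa\phi_3\|_s+o(1)\ .
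\]
Sum this over a finite partition $\sum\chi^3=1$, with bounded overlap, of a ball
outside which the gradients are small. By H\"older's inequality the upper limit of
the modulus of (\ref{sep}) is $O(\delta^{1/2})$. Letting $\delta\to0$ proves the claim.

\medskip\noindent{\it Step 2: the general case.} Split all three ripples into sectors
of width $\theta$. If one closed sector of a triple is disjoint from both others,
Step~1 applies after relabelling. Otherwise all three lie within $O(\theta)$ of one
line. For such a triple the leading terms given by (\ref{narrow}) cancel in the
antisymmetrization, which gains a factor $\theta$. By (\ref{orth}) these triples
contribute at most
$C\theta^{1/2}\|\pa\phi_1\|_p\|\pa\phi_2\|_s\|\pa\phi_3\|_s$ to (\ref{null1}), with $C$
independent of $\theta$. Let $n\to\infty$ and then $\theta\to0$. \eop

Smooth compactly supported coefficients can be absorbed in a ripple. So
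lemma~\ref{cubic} allows us to permute the three derivatives at will. In particular,
if the $v^\alpha$ are ripples and $\pa_\alpha v^\alpha$ is small, then
\begin{equation}\label{rule}
\int\pa_\gamma v^\alpha\,\pa_\alpha\phi_2\,\pa_\beta\phi_3\to0\ .
\end{equation}

\subsection{Gauge invariance and the choice of gauge}\label{gauge}

The theorem is local. We work in a coordinate ball with $|\det q|=1$, which may be
shrunk finitely many times. In this subsection the words bounded and small refer
to this ball. Define
\[
\fl(\sS Y)_{\mu\nu}=\pa_\mu Y_\nu+\pa_\nu Y_\mu\ ,\qquad
(\dv h)_\nu=\delta^{\alpha\mu}\pa_\alpha h_{\mu\nu}\ ,\qquad \sL=-\dv\sS\ .
\]
The divergence is {\it Euclidean}, so $\sL$ is elliptic, with the positive symbol
$|\xi|^2+\xi\otimes\xi$.

We begin with part (a). Let $y=x+X(x)$, where $X\to0$ in $C^1$ and $X$ is bounded in
$W^{2,p}$. We may cut $X$ off outside the ball. Let $\tilde h$, $\tilde f$ be the
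differences between the transformed fields and $q$, $\cF$. With
$Y_\mu=q_{\mu\nu}X^\nu$, the tensor transformation law gives
\begin{equation}\label{transf}
(\pa\tilde h)\circ y=\pa(h-\sS Y)+{\rm small}\ ,\qquad
\tilde f\circ y=f+{\rm small}\ ,
\end{equation}
since every omitted term has one of the factors $h$, $X$, $\pa X$. The transformed
fields again satisfy Assumptions 1--3.

The forms admitted in (\ref{defN}) do not see $\sS Y$. They reduce to operators of
order zero acting on $(\pa h,f)$. It therefore suffices to show that
$A(v\circ y)-(Av)\circ y\to0$ in $L^2$ whenever $A\in\cM^0$ and $v$ is bounded. Put
$y_t=x+tX$, $v_t=v\circ y_t$ and $X_t=(\pa y_t)^{-1}X$. Then
\[
\frac{\rmd}{\rmd t}\left((Av_t)\circ y_t^{-1}\right)
=\left([A,X_t^\alpha]\pa_\alpha v_t\right)\circ y_t^{-1}\ .
\]
By (\ref{cald}) the $L^2$ norm of this is at most $C\|\pa X_t\|_4\|v\|_4$, which tends
to zero uniformly for $0\leq t\leq1$. Integration in $t$ proves (a).

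Now take a cut-off $\chi$ and let
\begin{equation}\label{Y}
Y=-(1+\sL)^{-1}\dv(\chi h)\ .
\end{equation}
Then $\dv(h-\sS Y)=-Y$ where $\chi=1$. The field $Y$ is bounded in $W^{2,p}$ and tends
to zero in $W^{1,p}$ for every $p$, hence in $C^1$. Make the coordinate change
generated by $X^\mu=q^{\mu\nu}Y_\nu$ and drop the tildes. By (\ref{transf}),
{\it $\dv h$ is now small}, and $N$ has not changed.

Apply (\ref{Y}) to the new $h$. This time $Y\to0$ in $W^{2,p}$. We keep the
coordinates fixed and put $\hat h=h-\sS Y$. Thus $\pa(\hat h-h)$ is small, and
$\dv\hat h$ is bounded in $W^{2,p}$. Similarly, we add to the potential $a$ the
gradient of $(1-\Delta)^{-1}\dv(\chi a)$, after which $\dv a$ is bounded in $W^{2,p}$.

Set $V_\nu=g^{\alpha\beta}(\nabla_\alpha h_{\beta\nu}-\frac12\nabla_\nu h_{\alpha\beta})$
and $W=g^{\alpha\beta}\nabla_\alpha a_\beta$. Equations (\ref{em}), (\ref{ricci}) and the
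Maxwell equation
$g^{\alpha\beta}(\nabla_\alpha F_{\beta\nu}-C^\rho_{\alpha\beta}F_{\rho\nu}
-C^\rho_{\alpha\nu}F_{\beta\rho})=0$ become
\begin{eqnarray}
\fl g^{\alpha\beta}\nabla_\alpha\nabla_\beta h_{\mu\nu}
=\nabla_\mu V_\nu+\nabla_\nu V_\mu
-4(\cF_\mu{}^\rho f_{\nu\rho}+\cF_\nu{}^\rho f_{\mu\rho})
+Q_{\mu\nu}+\sigma q_{\mu\nu}+r_{\mu\nu}\ ,\label{wh}\\
\fl g^{\alpha\beta}\nabla_\alpha\nabla_\beta a_\nu
=\nabla_\nu W+V^\rho\cF_{\rho\nu}+\cF^{\alpha\rho}\nabla_\alpha h_{\rho\nu}
+Q_\nu+r_\nu\ .\label{wa}
\end{eqnarray}
Here $\sigma$ is a bounded scalar, and each $r$ is a fixed smooth field plus a small
one. Each $Q$ is a fixed linear combination of $q$-contractions of products of two
first derivatives of $(h,a)$. Its coefficients will not matter.

We have $g^{\alpha\beta}\pa_\alpha\pa_\beta\sS Y
=\sS(g^{\alpha\beta}\pa_\alpha\pa_\beta Y)+O(\pa g\,\pa^2Y)$, and the last term is small.
So (\ref{wh}) also holds for $\hat h$, with $V$ replaced by
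$\hat V=V-g^{\alpha\beta}\pa_\alpha\pa_\beta Y$. In particular
$\Box\hat h-\sS\hat V$ is bounded.

Take its Euclidean divergence. The field $\dv\Box\hat h$ equals $\Box\dv\hat h$ plus
derivatives of bounded terms. Hence $\sL\hat V$ is bounded in $W^{-1,p}$, and interior
elliptic estimates bound $\hat V$ in $W^{1,p}$. The same argument applied to (\ref{wa})
bounds $W$ in $W^{1,p}$. Both tend to zero weakly, so both are small by Rellich's
theorem, and so is $V$. It follows that $\Box\hat h$ and $\Box a$ are bounded.

Finally, let $\tau=q^{\mu\nu}h_{\mu\nu}$. The covector
$q^{\alpha\beta}\pa_\alpha h_{\beta\nu}-\frac12\pa_\nu\tau$ is small, and so is $\dv h$.
Taking the Euclidean divergence of the former gives $\Delta\tau\to0$ in $W^{-1,p}$.
We conclude that
\begin{equation}\label{tt}
\pa(\hat h^\mu{}_\mu)\ ,\qquad\nabla^\mu\hat h_{\mu\nu}\ ,\qquad\nabla^\mu a_\mu
\qquad\mbox{are small.}
\end{equation}

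\subsection{Derivation of the averaged equations}

Extend $g$ and $q$ from the ball to $\mathbb{R}^d$ as required in section~\ref{three}.
From now on $u=\chi(\hat h,a)$, where $\chi$ is supported in the ball and equals one
on a smaller ball $O$. The components of $u$ are ripples. Along a further
subsequence, (\ref{defN}) with {\it arbitrary} forms on $\cV$ defines a measure
$\hat N$. Over $O$ its quotient by $\cG$ is $N$. It is concentrated on the null cone by
ellipticity, and it takes values in $\cT_\xi\otimes\overline{\cT_\xi}$ by (\ref{tt}).
This proves (b).

The Maxwell equations in divergence form pass to the weak limit, because $g$
converges uniformly. In (\ref{ricci}) we have $C\to0$ weakly, so only the quadratic
terms remain. Their limits, and those in (\ref{em}), are computed from the total
measure $\hat N$. For $(e,b)\in\cT_\xi$ the amplitudes of $C$ and $f$ are
$\frac12(\xi_\mu e^\rho{}_\nu+\xi_\nu e^\rho{}_\mu-\xi^\rho e_{\mu\nu})$ and
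$\xi_\mu b_\nu-\xi_\nu b_\mu$. They give $C^\rho_{\rho\sigma}=0$,
$f_{\alpha\beta}\bar f^{\alpha\beta}=0$ and
\[
C^\rho_{\mu\sigma}\bar C^\sigma_{\rho\nu}+2f_{\mu\rho}\bar f_\nu{}^\rho
=\xi_\mu\xi_\nu\|(e,b)\|^2\ .
\]
This proves (\ref{back}).

We turn to (c). Write $\nabla_\alpha=\pa_\alpha+\Omega_\alpha$ on $\cV$. Since
$|\det q|=1$ and $\nabla_\alpha h^{\alpha\beta}$ is small,
$g^{\alpha\beta}\nabla_\alpha\nabla_\beta u$ differs from
$\Box u+2\Omega^\alpha\pa_\alpha u$ by a small term. On $O$, equations (\ref{wh}) and
(\ref{wa}) therefore read
\begin{equation}\label{system}
\fl\Box u=2(\hat K^\alpha-\Omega^\alpha)\pa_\alpha u+U\ ,\qquad
U=(\sS\hat V+\sigma q,\ \rmd W)+Q(\pa u,\pa u)+r\ ,
\end{equation}
where $2\hat K^\alpha\pa_\alpha u$ collects the terms $\cF f$ and $\cF\nabla h$. Put
$\hat K=\hat K^\alpha\xi_\alpha$ and $\Omega=\Omega^\alpha\xi_\alpha$. Directly from
(\ref{wh}) and (\ref{wa}),
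\begin{equation}\label{Khat}
\hat K(e,b)=\left(2(E_\mu b_\nu+E_\nu b_\mu),\ -{\textstyle\frac12}e_{\mu\nu}E^\nu\right)
\quad{\rm mod}\ \cG_\xi\ .
\end{equation}

For null $\xi$ choose smoothly a second null direction. Project all indices onto the
orthogonal complement of the two null directions, and remove the trace of $e$. This
defines a map $\varpi:\cV\to\cP_\xi$ which annihilates $\cG_\xi$ and $(q,0)$, and which
is the quotient map on $\cT_\xi$. By (\ref{Khat}), $\varpi\hat K=K\varpi$ on $\cT_\xi$.

Let $B$ be as in (c), supported over $O$. Let $\hat B$ be the coordinate matrix of the
form $(v,w)\mapsto(B\varpi v,\varpi w)_{\cP}$, extended off the cone to a test symbol
of order one, and let $B_n$ be its operator. With $\langle\,,\rangle$ denoting the
Euclidean $L^2$ product of components,
\begin{equation}\label{ident}
\langle[B_n,\Box]u,u\rangle
=\langle\Box u,B_n^\dagger u\rangle-\langle B_nu,\Box u\rangle\ .
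\end{equation}
We take the limit of this identity in three steps.

\medskip\noindent{\it The term $U$ does not contribute.} By the symbolic calculus, each
of $B_nu$ and $B_n^\dagger u$ equals $\pa_\gamma w^\gamma$ up to a small term. Here the
$w^\gamma$ are ripples supported in $O$, obtained from $u$ by the symbols
$-\rmi\delta^{\gamma\alpha}\xi_\alpha|\xi|^{-2}$ times that of $B_n$ or its adjoint. Fix
$\gamma$ and denote the components of $w^\gamma$ by $(w^{\mu\nu},w^\mu)$. Then
\begin{equation}\label{wtt}
\pa_\mu w^{\mu\nu}\ ,\qquad\pa_\mu w^\mu\ ,\qquad\pa(q_{\mu\nu}w^{\mu\nu})
\qquad\mbox{are small.}
\end{equation}
Indeed, by the properties of $\varpi$, these are first-order operators applied to $u$
whose principal symbols vanish on the null cone, which carries $\hat N$.

The terms $\sS\hat V$ and $\rmd W$ disappear by (\ref{wtt}), once two integrations by
parts have exchanged their derivative with $\pa_\gamma$. The term $\sigma q$
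disappears by (\ref{wtt}) directly, and $r$ because $\pa w\to0$ weakly.

The term $Q$ gives a sum of integrals of $\pa_\alpha u\,\pa_\beta u\,\pa_\gamma\bar w$,
in which all indices other than $\gamma$ are contracted. If $\alpha$ is contracted with
$\beta$, the limit is zero by (\ref{null0}). Otherwise $\alpha$ is contracted with a
tensor index of one of the three fields. Each of them has small divergence, by
(\ref{tt}) and (\ref{wtt}). So the limit is zero either directly or by (\ref{rule}).

\medskip\noindent{\it On the left of (\ref{ident}), $\Box$ may be replaced by $\Box_q$.}
The difference is $\pa_\alpha\kappa^{\alpha\beta}\pa_\beta$, with
$\kappa^{\alpha\beta}=g^{\alpha\beta}-q^{\alpha\beta}$. Expand each entry of $B_n$ in a
rapidly convergent sum of operators $c(x)P$, with $c\in C_c^\infty(O)$ and
$P\in\cM^1\cap S^1$. The commutator with $c$ contributes terms
containing $\kappa\,\pa u$ or $\pa(\kappa u)$, after an integration by parts, and
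these are small. There remain the integrals
\begin{equation}\label{quasi}
\int\left([P,\kappa^{\alpha\beta}]\pa_\beta\phi\right)\pa_\alpha\psi\ ,
\end{equation}
where $\phi$ is a component of $u$ and $\psi$ is a component of $c\bar u$.

The part $(1-\chi)\kappa$ is supported away from $\psi$ and tends to zero uniformly,
so it does not contribute. The sum $\chi\kappa^{\alpha\beta}+\chi\hat h^{\alpha\beta}$ has
a small gradient. By (\ref{cald}) we may therefore replace $\kappa$ in (\ref{quasi}) by
$-\chi\hat h$. Lemma~\ref{comm} then expresses (\ref{quasi}) through the integrals
\[
\int\pa_\gamma(A\chi\hat h^{\alpha\beta})\,\pa_\beta(A'\phi)\,\pa_\alpha(A''\psi)\ .
\]
The three fields are ripples, and $\pa_\beta(A\chi\hat h^{\alpha\beta})$ is small by
(\ref{tt}). These integrals tend to zero by (\ref{rule}). The convergence is uniform
in the random parameter, since (\ref{rule}) allows any bounded sequence of
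multipliers. Dominated convergence of the series completes this step.

\medskip\noindent{\it The linear terms.} What is left is the usual computation for linear
systems (compare \cite{dencker,gmmp}). Let
$H=\xi^\alpha\pa_{x^\alpha}-\frac12(\pa_\alpha q^{\mu\nu})\xi_\mu\xi_\nu\pa_{\xi_\alpha}$
be the geodesic spray, which is tangent to the null cone. The operator
$[B_n,\Box_q]$ has, to leading order, the order-two test symbol $-2\rmi H\hat B$.
Lower-order terms do not contribute, since $u\to0$ in $L^2$. Thus (\ref{system}) and
(\ref{ident}) give
\[
\int\tr\left[\left(H\hat B-\hat B\Omega-\Omega^\dagger\hat B
+\hat B\hat K+\hat K^\dagger\hat B\right)\rmd\hat N\right]=0\ .
\]
Only the restriction of the bracketed form to $\cT_\xi$ matters. Parallel transport
preserves $\cT_\xi$ and commutes with the quotient map, so the first three terms
represent $\dot B$. The last two represent $BK+K^\dagger B=[B,K]$. This is (\ref{kin}),
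and a partition of unity completes the proof of theorem~\ref{main}. \eop

\subsection{An exact example with complete conversion}

Let $d=4$ and $\Lambda=0$. A Harrison transformation \cite{harrison} of the polarized
Gowdy metrics gives the electrovacuum solutions
\[
\fl g=\sech^2\!\Phi\,\rmd z^2+\cosh^2\!\Phi\left[\rme^{2\Theta}(-\rmd t^2+\rmd x^2)
+t^2\rmd y^2\right]\ ,\qquad F=\rmd(\tanh\Phi)\wedge\rmd z\ .
\]
Here $t>0$, and $\Phi(t,x)$, $\Theta(t,x)$ satisfy
\[
\fl\Phi_{tt}+t^{-1}\Phi_t-\Phi_{xx}=0\ ,\qquad
\Theta_t=t(\Phi_t^2+\Phi_x^2)\ ,\qquad\Theta_x=2t\Phi_t\Phi_x\ .
\]
Related solutions were used to study conversion in \cite{mt}. Following the vacuum
examples of \cite{gw2}, take
\[
\Phi_n=\ln t+n^{-1/2}J_0(nt)\cos nx\ ,\qquad\Theta_n(1,0)=1/\pi\ .
\]
The asymptotics of the Bessel function show that the gradients are locally bounded,
and that $\Phi_n\to\ln t$ and $\Theta_n\to\ln t+t/\pi$. So Assumptions 1--3 hold, with
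$N\neq0$.

The waves have $\xi\propto\rmd t\pm\rmd x$, for which a perturbation proportional to
$-\rmd t^2+\rmd x^2$ is pure gauge. Varying $\Phi$ in the other components shows that
$N$ has rank one, with polarization
\[
\psi=\left(2\tanh\Phi\,(\hat y\otimes\hat y-\hat z\otimes\hat z),\
\sech\Phi\,\hat z\right)\ ,\qquad\Phi=\ln t\ .
\]
The unit covectors $\hat y$, $\hat z$ are parallel along these rays, and
$E=-\dot\Phi\sech\Phi\,\hat z$. Substitution in (\ref{mix}) confirms that
$\dot\psi=K\psi$, and $\|\psi\|^2=2$.

The electromagnetic fraction of the wave energy is $\sech^2\Phi=4t^2/(1+t^2)^2$. The
waves are purely electromagnetic at $t=1$ and become purely gravitational as
$t\to0$ or $t\to\infty$. Hence neither species satisfies a Vlasov equation by itself,
and the mixing term in (\ref{kin}) cannot be omitted.

\section{Concluding remarks}

We have replaced the formal system (\ref{spsys}) of \cite{sp} by the closed equations
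(\ref{kin}) and (\ref{back}), and proved them for exact solutions of the
Einstein--Maxwell equations. In the limit, the nonlinear terms influence the
intensity, spectrum and polarization of the waves only through the average fields
$q$ and $\cF$. This extends the scalar transport law of \cite{hl2} to the whole
coherency matrix, including the correlations between gravitons and photons.
Part (a) of the theorem also extends the gauge invariance of the effective
stress-energy tensor \cite{isaac,anderson,sp} to this matrix.

The theorem assumes smooth average fields and gives no rate of convergence. We have
not shown that every solution $(q,\cF,N)$ of the averaged system is generated by
exact solutions. This converse would be the polarized version of the reverse
Burnett conjecture \cite{burnett,survey}.

\end{document}
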